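\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hor}{\mathrm{H\ddot{o}r}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[Hörmander Calculus on $\SL_3$]{Hörmander-Type Functional Calculus on $\SL_3$ and Approximation by Schur Multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

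\begin{abstract}
We prove that $\SL_3(\R)$, $\SL_3(\C)$ and their lattices have the property of completely bounded approximation by Schur multipliers on the Schatten class $S^p$, with constant $1$, for $\frac43\le p\le 4$. By a theorem of Lafforgue and de la Salle (2011) they fail this property for every other $p$. The result follows from a Hörmander-type multiplier theorem for functions of $\log\|g\|$ which requires no decay at infinity. Its proof uses Fourier inversion in terms of imaginary powers, as in the work of Haase and Pannasch, and combines it with a Cotlar-type identity that reduces an $S^4$-estimate in rank two to operator norm estimates in rank one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 2011, Lafforgue and de la Salle \cite{LS11} introduced a scale of approximation properties for a locally compact group $G$. For a bounded continuous function $\varphi$ on $G$ let $\|\varphi\|_{M_p(G)}$ be the completely bounded norm of the Schur multiplier with symbol $(x,y)\mapsto\varphi(x^{-1}y)$ on $S^p(L^2(G))$. Let $\Lambda_p(G)$ be the infimum of all $C$ for which there is a net $(\varphi_\alpha)$ in the Fourier algebra $A(G)$ with
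\[
\varphi_\alpha\to 1 \ \text{ uniformly on compact sets}\quad\text{and}\quad \sup_\alpha\|\varphi_\alpha\|_{M_p(G)}\le C .
\]
If $\Lambda_p(G)<\infty$, then $G$ has the property of \emph{completely bounded approximation by Schur multipliers on $S^p$}. For $p=2$ this is no restriction. For $p=\infty$ it is weak amenability, which a connected simple Lie group with finite centre has if and only if its real rank is at most one \cite{CH89,Ha16}. For the exponents in between one has the following.

\begin{thm}[Lafforgue and de la Salle, 2011]\label{t.LS}
Let $1\le p\le\infty$.
\begin{itemize}
\item[a)] If $p>4$ or $p<\frac43$, then $\Lambda_p(\SL_3(\R))=\infty$.
\item[b)] If $\Gamma$ is a lattice in a second countable locally compact group $G$, then $\Lambda_p(\Gamma)=\Lambda_p(G)$.
\end{itemize}
\end{thm}

They deduced that the noncommutative $L^p$-space of $\SL_3(\Z)$ fails the operator space approximation property for these $p\in(1,\infty)$, by showing that this property would force $\Lambda_p(\SL_3(\Z))=1$. De Laat and de la Salle \cite{LS18} proved later that the interval of exponents not excluded for $\SL_n(\R)$ shrinks to $\{2\}$ as $n\to\infty$.

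The range $\frac43\le p\le4$, $p\ne2$, has remained open. To our knowledge, no simple Lie group of higher rank was known to satisfy $\Lambda_p<\infty$ for a single $p\neq2$. The problem is connected with Connes' rigidity conjecture and with the Kakeya conjecture; see \cite{dlS26} and the recent account in \cite{GLP26}. Hörmander--Mikhlin theorems on $\SL_n(\R)$ were proved in \cite{PRS22,CGPT24}. They cover all $1<p<\infty$ and require the symbol to decay at infinity, so they do not produce approximations of the constant function.

\subsection*{Main results}

We settle the problem for $\SL_3$.

\begin{thm}\label{t.ap}
Let $\frac43\le p\le4$. Then $\Lambda_p(H)=1$ for every closed subgroup $H$ of $\SL_3(\C)$.
\end{thm}

\begin{cor}\label{c.ap}
Let $H$ be $\SL_3(\R)$, $\SL_3(\C)$ or a lattice in one of these groups, for instance $\SL_3(\Z)$. Then $\Lambda_p(H)<\infty$ if and only if $\frac43\le p\le4$.
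\end{cor}

Theorem \ref{t.ap} is derived from a multiplier theorem. From now on $G:=\SL_3(\C)$ and
\[
\ell(g):=\log\|g\|\qquad(g\in G),
\]
where $\|g\|$ is the Hilbert--Schmidt norm. Fix $\eta\in C_c^\infty(\frac12,2)$ with $\sum_{k\in\Z}\eta(2^{-k}\lambda)=1$ for $\lambda>0$. The Hörmander space $\Hor^{\beta,2}$ consists of the functions $m$ on $(0,\infty)$ with
\[
\|m\|_{\Hor^{\beta,2}}:=\sup_{t>0}\|\eta\, m(t\,\cdot)\|_{W^{\beta,2}(\R)}<\infty .
\]

\begin{thm}\label{t.hor}
For $\frac43\le p\le4$ and $m\in\Hor^{15,2}$ one has
\[
\|m\circ\ell\|_{M_p(G)}\lesssim\|m\|_{\Hor^{15,2}} .
\]
\end{thm}

The range of $p$ is optimal, because for any other $p$ the estimate would contradict Theorem \ref{t.LS}. We have not tried to lower the number $15$.

Our use of imaginary powers follows the work of Haase and Pannasch \cite{HP22}, which builds on that of Meda \cite{Me90} and of Kriegler and Weis \cite{KW18}. There a multiplier is localized by \emph{holomorphic} cut-off functions through a Calderón-type reproducing formula. Each piece is expanded by Fourier inversion in terms of a group of imaginary powers, and the pieces are reassembled by Littlewood--Paley theory. The theorems of \cite{HP22} cannot be quoted here, since they assume a bounded $H^\infty$-calculus and a growth bound for the imaginary powers. We have to establish substitutes for both.

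Our imaginary powers are the symbols $\|x^{-1}y\|^{\ii s}$, and we estimate them by means of Gaussians in the matrix $x^{-1}y$. The Gaussians lead to an identity (see \eqref{e.cotlar}) which bounds the square of an $S^4$-multiplier norm by the norm itself. This device is due to Cotlar \cite{Co55}; for noncommutative versions see Mei and Ricard \cite{MR17}. The special role of the exponent $4$ is familiar from the work of Fefferman \cite{Fe73} and Córdoba \cite{Co77} on the planar Bochner--Riesz problem. The passage from one dyadic piece to all of them is in the spirit of Carbery \cite{Ca86} and Seeger \cite{Se88}.

\subsection*{Synopsis}

Section \ref{s.bil} bounds bilinear Schur multipliers on $S^4\times S^4$ by linear ones on $S^\infty$. Section \ref{s.one} supplies the required $S^\infty$-estimates. Section \ref{s.imag} contains the Cotlar identity and the growth bound for the imaginary powers. Theorem \ref{t.hor} is proved in Section \ref{s.hor}, and Theorem \ref{t.ap} in Section \ref{s.app}. Standard facts and two quoted results are collected in Appendix \ref{s.aux}.

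\subsection*{Notation and Terminology}

We write $F\lesssim F'$ if $F\le cF'$ with an absolute constant $c$, and $F\eqsim F'$ if also $F'\lesssim F$. For vectors and matrices of size at most $3\times3$, $\|\cdot\|$ is the Euclidean norm. We regard $E:=\C^{3\times3}$ as a real Euclidean space, denote its Schwartz space by $\cS(E)$, and put
\[
[\Theta]:=\max_{|\alpha|\le13}\,\sup_{W\in E}\,(1+\|W\|)^{14}|\partial^\alpha\Theta(W)|,
\qquad \gamma_u(W):=\exp(-e^u\|W\|^2).
\]

Let $I,J$ be finite sets. For $a,\sigma\in\C^{I\times J}$, $\|a\|_p$ is the Schatten norm, $\sigma\circ a$ is the entrywise product, and $\|\sigma\|_{M_p}$ is the norm of $a\mapsto\sigma\circ a$ on $S^p$. Indicator functions are identified with diagonal projections.

For a kernel $\sigma$ on a product $X\times X'$ of arbitrary sets, $\|\sigma\|_{M_p(X\times X')}$ is the supremum of $\|(\sigma(x_i,y_j))_{i,j}\|_{M_p}$ over all finite families $(x_i)$ in $X$ and $(y_j)$ in $X'$, with repetitions allowed. For bounded continuous $\varphi$ one has $\|\varphi\|_{M_p(G)}=\|\varphi(x^{-1}y)\|_{M_p(G\times G)}$ by \cite[Section 1]{LS11}, and likewise for closed subgroups. So all estimates below concern finite matrices. We use $\ell$ also for the kernel $\ell(x^{-1}y)$, and we note that
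\begin{equation}\label{e.ell}
\ell(g)>\tfrac12,\qquad \ell(gh)\le\ell(g)+\ell(h),\qquad \ell(g^{-1})\le2\ell(g).
\end{equation}

\section{Bilinear Schur Multipliers}\label{s.bil}

For $\Sigma:I\times I\times J\to\C$ and $a,b\in\C^{I\times J}$ define
\[
B_\Sigma(a,b)(i,i'):=\sum_{j\in J}\Sigma(i,i',j)\,a(i,j)\,\overline{b(i',j)} .
\]
Thus $B_1(a,b)=ab^*$. Let $\|\Sigma\|_\cB$ be the best constant in
\[
\|B_\Sigma(a,b)\|_2\le\|\Sigma\|_\cB\,\|a\|_4\|b\|_4 .
\]
Multiplying $\Sigma$ by $\sigma(i,j)$ or by $\sigma(i',j)$ increases $\|\Sigma\|_\cB$ at most by the factor $\|\sigma\|_{M_4}$. Interchanging $i$ and $i'$ does not change it. Since $\|a\|_4^2=\|aa^*\|_2$, we have
\begin{equation}\label{e.square}
\|\sigma\|_{M_4}^2\le\bigl\|\sigma(i,j)\overline{\sigma(i',j)}\bigr\|_\cB .
\end{equation}

\begin{lem}\label{l.bil}
One has
\[
\|\Sigma\|_\cB^2\le\max_i\|\Sigma(i,\cdot,\cdot)\|_{M_\infty}\,\max_{i'}\|\Sigma(\cdot,i',\cdot)\|_{M_\infty}.
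\]
\end{lem}

\begin{proof}
The $i$-th row of $B_\Sigma(a,b)$ is the image of the $i$-th row of $a$ under the matrix $\Sigma(i,\cdot,\cdot)\circ\bar b$. Summing the squared norms of the rows gives
\[
\|B_\Sigma(a,b)\|_2\le\max_i\|\Sigma(i,\cdot,\cdot)\|_{M_\infty}\,\|a\|_2\|b\|_\infty .
\]
The same argument for the columns gives the corresponding estimate on $S^\infty\times S^2$. Bilinear complex interpolation yields the claim.
\end{proof}

\section{Gaussian Cut-Off Functions in Rank One}\label{s.one}

In this section $N\ge1$, and $D_i\in\C^{3\times2}$ $(i\in I)$ and $Z_j\in\C^{2\times3}$ $(j\in J)$ satisfy
\[
\|D_i\|\le e^N,\qquad\|Z_j\|\le1 .
\]
We estimate Schur multipliers that are functions of $D_iZ_j$. Up to a row factor and a column factor, $\|D_iZ_j\|^2$ is the hyperbolic cosine of a distance in hyperbolic $3$-space when $D_i$ and $Z_j$ have rank two. So what follows is an elementary version of the rank one theory of De Cannière and Haagerup \cite{DH85}.

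\begin{lem}\label{l.normal}
Suppose that all $D_i$ and $Z_j$ are non-zero. Then $I$ and $J$ can each be split into three parts with the following property. On each of the nine blocks, after replacing $D_i$ by $D_iO$ and $Z_j$ by $O^*Z_j$ for a suitable unitary $O$, one has
\[
D_i=\bigl(d_i,\ \xi_id_i+d_i'\bigr),\qquad Z_j=\begin{pmatrix}-\zeta_jz_j+z_j'\\ z_j\end{pmatrix},
\]
where $\xi_i,\zeta_j\in\C$, $d_i'\perp d_i$, $z_j'\perp z_j$, $\|d_i\|\eqsim\|D_i\|$ and $\|z_j\|\eqsim\|Z_j\|$. Moreover,
\begin{equation}\label{e.normal}
\|D_iZ_j\|^2=\|d_i\|^2\|z_j\|^2|\xi_i-\zeta_j|^2+\|d_i\|^2\|z_j'\|^2+\|d_i'\|^2\|z_j\|^2 .
\end{equation}
\end{lem}

\begin{proof}
Fix three unitary $2\times2$ matrices whose first columns are pairwise linearly independent. Then so are their second columns. For each $i$, the first column of $D_iO$ has norm $\eqsim\|D_i\|$ for at least two of these three matrices $O$. For each $j$ the same holds for the second row of $O^*Z_j$. Split $I$ and $J$ according to the possible exception. On each block at least one $O$ works for all rows and all columns. Now define $\xi_i,d_i',\zeta_j,z_j'$ by orthogonal projection. Then
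\[
D_iZ_j=(\xi_i-\zeta_j)d_iz_j+d_iz_j'+d_i'z_j,
\]
and the three summands are orthogonal.
\end{proof}

The first estimate concerns a single cut-off and loses a factor $N$.

\begin{lem}\label{l.unit}
For $\Theta_j\in\cS(E)$ $(j\in J)$ one has
$\|\Theta_j(D_iZ_j)\|_{M_\infty}\lesssim N\max_j[\Theta_j]$.
\end{lem}

\begin{proof}
A dyadic partition of unity gives $\Theta_j=\sum_{k\ge0}\Theta_{j,k}(2^{-k-1}\,\cdot)$, where $\Theta_{j,k}$ is supported in the unit ball and $\|\Theta_{j,k}\|_{C^{13}}\lesssim2^{-k}[\Theta_j]$. The factor $2^{-k-1}$ can be absorbed in $D_i$. So we may suppose that each $\Theta_j$ is supported in the unit ball and has $C^{13}$-norm at most $1$.

Split $I$ into the class $\{\|D_i\|\le1\}$ and $O(N)$ classes on which $\|D_i\|$ is constant up to a factor $2$. Split $J$ likewise, with exceptional class $\{\|Z_j\|\le e^{-N}\}$. By Lemma \ref{l.schur}.b) it suffices to bound each block by an absolute constant. On a block we may multiply all $D_i$ by a scalar and all $Z_j$ by its inverse. If $\max\|D_i\|\max\|Z_j\|\le1$, we can thus make both families bounded, and Lemma \ref{l.schur}.c) applies.

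Otherwise neither class is exceptional, and we may suppose $\|Z_j\|\eqsim1$ and $\|D_i\|\eqsim\lambda\ge1$. Pass to one of the blocks of Lemma \ref{l.normal}. By \eqref{e.normal} the symbol vanishes unless
\[
|\xi_i-\zeta_j|\lesssim1/\lambda,\qquad\|z_j'\|\lesssim1/\lambda,\qquad\|d_i'\|\lesssim1 .
\]
Discard the columns and rows that violate the last two conditions, and tile $\C$ by squares of side $1/\lambda$. For the square with centre $\zeta$ let $C$ be the set of those $j$ for which $\zeta_j$ lies in the square. Let $\tilde C$ be the set of those $i$ with $|\xi_i-\zeta|\lesssim1/\lambda$. The sets $\tilde C$ have bounded overlap, and the symbol is supported in $\bigcup\tilde C\times C$. On $\tilde C\times C$ put
\[
T:=\begin{pmatrix}1/\lambda&-\zeta\\0&1\end{pmatrix}.
\]
Then the matrices
\[
D_iT=\bigl(d_i/\lambda,\ (\xi_i-\zeta)d_i+d_i'\bigr),\qquad
T^{-1}Z_j=\begin{pmatrix}\lambda(\zeta-\zeta_j)z_j+\lambda z_j'\\ z_j\end{pmatrix}
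\]
are bounded, and their product is $D_iZ_j$. Parts c) and d) of Lemma \ref{l.schur} conclude the proof.
\end{proof}

For slowly varying superpositions of Gaussians there is no loss.

\begin{lem}\label{l.slow}
Let $g_j:\R\to\C$ $(j\in J)$ be Lipschitz functions supported in $[-N,N]$ with $|g_j'|\le N^{-2}$. Then
\[
\Bigl\|\int_\R g_j(u)\,\gamma_u(D_iZ_j)\,du\Bigr\|_{M_\infty}\lesssim1 .
\]
\end{lem}

\begin{proof}
Note that $|g_j|\le1/N$ and $\|D_iZ_j\|^2=\tr(D_i^*D_i\,Z_jZ_j^*)$. Consider first the rows with $\|D_i\|\le e^{-N}$, or the columns with $\|Z_j\|\le e^{-2N}$. There the kernel $e^u\|D_iZ_j\|^2$ has $M_\infty$-norm at most $1$ for $u\le N$. Hence $\gamma_u(D_iZ_j)$ has norm at most $e$, and the claim follows on these blocks.

On the remaining rows and columns we pass to one of the blocks of Lemma \ref{l.normal}. By \eqref{e.normal},
\[
\|D_iZ_j\|^2=e^{a_i+b_j}Q_{ij},\qquad Q_{ij}=|\xi_i-\zeta_j|^2+h_i+h_j',
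\]
where $h_i,h_j'\ge0$ and $|a_i|,|b_j|\lesssim N$. Gaussian kernels are positive definite, so $\|\exp(-rQ_{ij})\|_{M_\infty}\le1$ for every $r\ge0$. Substituting $u=v-a_i-b_j$, we write the symbol as
\[
\int g_j(v-a_i-b_j)\exp(-e^vQ_{ij})\,dv ,
\]
where $v$ may be restricted to a fixed interval of length $O(N)$. For such $v$,
\[
g_j(v-a_i-b_j)=\int\one_{\{t>a_i\}}\;g_j'(v-t-b_j)\,dt ,
\]
and $t$ may be restricted to a fixed interval of length $O(N)$ as well. The integrand is a function of $i$ times a function of $j$, of modulus at most $N^{-2}$. Integration in $t$ and $v$ proves the claim.
\end{proof}

\section{Growth of Imaginary Powers}\label{s.imag}

\begin{defn}
Let $N\ge1$. An \textbf{$N$-system} consists of finite families $(U_i)_{i\in I}$ and $(Y_j)_{j\in J}$ in $E$ such that
\[
U_ie_1=e_1,\qquad\|U_i\|\le e^N,\qquad\|Y_j\|\le1 ,
\]
where $e_1$ is the first unit vector of $\C^3$. With it we associate the $E$-valued functions
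\[
V:=U_iY_j,\qquad V':=U_{i'}Y_j,\qquad W:=V-V'
\]
of $(i,i',j)$. We regard $V$ also as a function on $I\times J$.
\end{defn}

An $N$-system is an $N'$-system for every $N'\ge N$. The point of the normalization is that the first column of $U_i-U_{i'}$ vanishes. Hence
\begin{equation}\label{e.rank}
W=DZ_j,
\end{equation}
where $D$ consists of the last two columns of $U_i-U_{i'}$ and $Z_j$ consists of the last two rows of $Y_j$. If $i$ is fixed, then $V$ depends on $j$ only, and $D$ on $i'$ only. So Section \ref{s.one} applies, with $3N$ in place of $N$, to $W$ and also to $e^{u/2}W$ for $u\le N$. The same is true if $i'$ is fixed, with $V'$ in the role of $V$.

\begin{lem}\label{l.cut}
Let an $N$-system be given, and let $u,v\le N$.
\begin{itemize}
\item[a)] $\|\Theta(e^{u/2}V)\|_{M_4}\lesssim\sqrt N\,[\Theta]$ for $\Theta\in\cS(E)$.
\item[b)] For each bounded set $\mathcal F\subseteq\cS(E\times E)$ there is a constant $c_{\mathcal F}$, depending only on $\mathcal F$, such that $\|\Phi(e^{u/2}V,e^{v/2}V')\|_\cB\le c_{\mathcal F}N$ for all $\Phi\in\mathcal F$.
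\end{itemize}
\end{lem}

\begin{proof}
a) For $A\in E$ let $\Theta_A:=\Theta(A)\overline{\Theta(A-\cdot)}$. The inequality $1+\|w\|\le(1+\|A\|)(1+\|A-w\|)$ gives $[\Theta_A]\le[\Theta]^2$. With $A=e^{u/2}V$ we have
\[
\Theta(e^{u/2}V)\overline{\Theta(e^{u/2}V')}=\Theta_A(e^{u/2}W).
\]
For fixed $i$, Lemma \ref{l.unit} bounds the $M_\infty$-norm of this symbol by a multiple of $N[\Theta]^2$. The case of fixed $i'$ is symmetric. Now use Lemma \ref{l.bil} and \eqref{e.square}.

b) Expand $\Phi$ in tensor products of Hermite functions on $E$. The coefficients decrease rapidly, uniformly on $\mathcal F$, while the seminorms $[\,\cdot\,]$ of the Hermite functions grow polynomially. Apply a) to both factors of each term.
\end{proof}

The next proposition is the main step of the paper.

\begin{prop}\label{p.cotlar}
Let $\omega:\R\to\C$ be Lipschitz and supported in $[-N,N]$, with $|\omega'|\le N^{-2}$, and put $\phi:=\int\omega(u)\gamma_u\,du$. Then $\|\phi(V)\|_{M_4}\lesssim1$ for every $N$-system.
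\end{prop}

\begin{proof}
We may suppose that $\omega$ is real. Since $|\omega|\le1/N$,
\begin{equation}\label{e.small}
\iint|\omega(u)\omega(v)|\,e^{-|u-v|/2}\,du\,dv\lesssim\frac1N .
\end{equation}
Define
\begin{align*}
H(V,W)&:=\iint_{u<v}\omega(u)\omega(v)\,\gamma_u(V)\gamma_v(W)\,du\,dv,\\
\cE&:=\iint_{v<u}\omega(u)\omega(v)\,\gamma_u(V)\bigl(\gamma_v(V')-\gamma_v(W)\bigr)\,du\,dv,
\end{align*}
and let $\cE'$ be obtained from $\cE$ by interchanging $V$ and $V'$. In the double integral for $\phi(V)\phi(V')$, the region $v<u$ contributes $\phi(V)\phi(W)-H(V,W)+\cE$. The other region is symmetric. Hence
\begin{equation}\label{e.cotlar}
\phi(V)\phi(V')=\bigl(\phi(V)+\phi(V')\bigr)\phi(W)-H(V,W)-H(V',W)+\cE+\cE' .
\end{equation}
We show that $\phi(W)$, $H(V,W)$ and $\cE$ have $\cB$-norm $\lesssim1$. By symmetry the same then holds for $H(V',W)$ and $\cE'$.

\emph{The term $\phi(W)$.} By \eqref{e.rank} and Lemma \ref{l.slow}, its $M_\infty$-norm is $\lesssim1$ both for fixed $i$ and for fixed $i'$. Lemma \ref{l.bil} applies.

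\emph{The term $\cE$.} Let $v<u$ and $\varepsilon:=e^{(v-u)/2}$. Then
\[
\gamma_u(V)\bigl(\gamma_v(V')-\gamma_v(W)\bigr)=\Phi_\varepsilon(e^{u/2}V,e^{v/2}V'),
\]
where
\[
\Phi_\varepsilon(A,A'):=e^{-\|A\|^2}\bigl(e^{-\|A'\|^2}-e^{-\|A'-\varepsilon A\|^2}\bigr).
\]
The quadratic forms $\|A\|^2+\|A'-tA\|^2$, $0\le t\le1$, are uniformly positive definite. Therefore $\{\Phi_\varepsilon/\varepsilon:0<\varepsilon\le1\}$ is bounded in $\cS(E\times E)$. By Lemma \ref{l.cut}.b) the symbol above has $\cB$-norm $\lesssim\varepsilon N$. So $\|\cE\|_\cB\lesssim1$ by \eqref{e.small}.

\emph{The term $H(V,W)$.} For fixed $i$ we have $H(V,W)=\int g_j(v)\gamma_v(W)\,dv$ with
\[
g_j(v):=\omega(v)\int_{-\infty}^v\omega(u)\gamma_u(U_iY_j)\,du .
\]
These functions are supported in $[-N,N]$ and satisfy $|g_j'|\le3N^{-2}$. By Lemma \ref{l.slow} the $M_\infty$-norm is $\lesssim1$.

Now fix $i'$. The argument just given bounds $H(V',W)$, so it remains to consider
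\[
H(V,W)-H(V',W)=\iint_{u<v}\omega(u)\omega(v)\bigl(\gamma_u(V'+W)-\gamma_u(V')\bigr)\gamma_v(W)\,du\,dv .
\]
Put $\varepsilon:=e^{(u-v)/2}$ and $A_j:=e^{u/2}U_{i'}Y_j$. The integrand equals $\omega(u)\omega(v)\Theta_j(e^{v/2}W)$, where
\[
\Theta_j(w):=\bigl(e^{-\|A_j+\varepsilon w\|^2}-e^{-\|A_j\|^2}\bigr)e^{-\|w\|^2}.
\]
All derivatives of the Gaussian are bounded, so $[\Theta_j]\lesssim\varepsilon$ uniformly in $A_j$. By Lemma \ref{l.unit} and \eqref{e.small}, the difference has $M_\infty$-norm $\lesssim1$. Lemma \ref{l.bil} now gives $\|H(V,W)\|_\cB\lesssim1$.

Finally, $M:=\|\phi(V)\|_{M_4}$ is finite because $I$ and $J$ are finite. By \eqref{e.square} and \eqref{e.cotlar} we have $M^2\lesssim M+1$, and hence $M\lesssim1$.
\end{proof}

A reproducing formula turns this into a bound for imaginary powers. Part a) below has the mixed polynomial and exponential form considered in \cite{HP22}.

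\begin{prop}\label{p.imag}
For every $N$-system with $\|V\|\ge e^{-N}$ and all $s\in\R$:
\begin{itemize}
\item[a)] $\bigl\|\,\|V\|^{\ii s}\bigr\|_{M_4}\lesssim(1+N|s|)^2e^{\pi|s|/4}$;
\item[b)] $\bigl\|\,\|V\|^{\ii s}\bigr\|_{M_4}\lesssim(1+N|s|)^{13}$.
\end{itemize}
\end{prop}

\begin{proof}
a) Let $\Theta(A):=\|A\|^2e^{-\|A\|^2}$, so that $\Theta(e^{u/2}V)=-\partial_u\gamma_u(V)$. Then
\[
\Gamma(1+\ii t)\,\|V\|^{-2\ii t}=\int_\R e^{\ii tu}\,\Theta(e^{u/2}V)\,du\qquad(t\in\R),
\]
and $|\Gamma(1+\ii t)|\ge e^{-\pi|t|/2}$. Take $\chi\in C_c^\infty(-5,5)$ with $0\le\chi\le1$ and $\chi=1$ on $[-4,4]$. Integration by parts gives
\[
\int\chi(u/N)e^{\ii tu}\,\Theta(e^{u/2}V)\,du=\int\omega(u)\gamma_u(V)\,du,
\qquad\omega(u):=\partial_u\bigl(\chi(u/N)e^{\ii tu}\bigr).
\]
Here $|\omega'|\lesssim N^{-2}(1+N|t|)^2$. By Proposition \ref{p.cotlar}, with $5N$ in place of $N$, this part has $M_4$-norm $\lesssim(1+N|t|)^2$.

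It remains to see that $\int_{|u|\ge4N}\|\Theta(e^{u/2}V)\|_{M_4}\,du\lesssim1$. The kernel $\|V\|^2=\tr(U_i^*U_i\,Y_jY_j^*)$ has $M_\infty$-norm at most $e^{2N}$. So for $u\le-4N$ the integrand is at most $e^{1+u+2N}$. For $u\ge4N$ we have $\|e^{u/2}V\|\ge e^{u/4}$. We may therefore replace $\Theta$ by a smooth truncation $\Theta_u$ which agrees with $\Theta$ outside the ball of radius $e^{u/4}$ and satisfies $[\Theta_u]\lesssim e^{-u}$. Lemma \ref{l.cut}.a), with $u$ in place of $N$, then bounds the integrand by a multiple of $\sqrt u\,e^{-u}$. Taking $t=-s/2$ proves a).

b) By a) we may suppose $|s|\ge1$. Take $\psi\in C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\psi(\cdot-k)=1$, and put $\Theta^s(A):=\psi(\log\|A\|)\|A\|^{\ii s}$. Then $[\Theta^s]\lesssim|s|^{13}$ and
\[
\|V\|^{\ii s}=\sum_{|k|\le N+1}e^{\ii sk}\,\Theta^s(e^{-k}V).
\]
Lemma \ref{l.cut}.a), with $4N$ in place of $N$, gives the bound $N^{3/2}|s|^{13}$.
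\end{proof}

\section{Bounded Hörmander Calculus}\label{s.hor}

We return to $G=\SL_3(\C)$. For $o\in G$ and $R\ge1$ let
\[
B(o,R):=\{x\in G:\ell(o^{-1}x)\le R\}.
\]
Fourier inversion first gives a calculus on the rows of a ball, together with the cost of freezing the row variable at the centre.

\begin{prop}\label{p.local}
Let $B=B(o,R)$ with $R\ge1$. For $T>0$ and $\mu\in W^{15,2}(\R)$ one has
\begin{align}
\bigl\|\mu(\ell(x^{-1}y)/T)\bigr\|_{M_4(B\times G)}&\lesssim\bigl(1+\tfrac RT\bigr)^{13}\|\mu\|_{W^{15,2}},\label{e.local}\\
\bigl\|\mu(\ell(x^{-1}y)/T)-\mu(\ell(o^{-1}y)/T)\bigr\|_{M_4(B\times G)}&\lesssim\tfrac RT\bigl(1+\tfrac RT\bigr)^{13}\|\mu\|_{W^{15,2}}.\label{e.freeze}
\end{align}
\end{prop}

\begin{proof}
By translation we may suppose that $o$ is the identity. Put
\[
\delta(x,y):=\ell(x^{-1}y)-\ell(y),
\]
so that $|\delta|\le2R$ on $B\times G$ by \eqref{e.ell}. For $x\in B$ let $c_x:=\|x^{-1}e_1\|^{-1}\in[e^{-2R},e^R]$, and choose a unitary $k_x$ such that $U_x:=c_xk_xx^{-1}$ fixes $e_1$. Then $\|U_x\|,\|U_x^{-1}\|\le e^{3R}$. Together with $Y_y:=y/\|y\|$, any finite families of points $x$ and $y$ give a $3R$-system with
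\[
\|V\|=c_xe^{\delta(x,y)}\ge e^{-3R}.
\]
The row factor $c_x^{\ii s}$ is unimodular, so Proposition \ref{p.imag}.b) yields
\begin{equation}\label{e.group}
\|e^{\ii s\delta}\|_{M_4(B\times G)}\lesssim(1+R|s|)^{13}\qquad(s\in\R).
\end{equation}
Write $\mu(\lambda)=\int\check\mu(s)e^{\ii s\lambda}\,ds$. By the Cauchy--Schwarz inequality,
\[
\int|\check\mu(s)|(1+|s|)^{14}\,ds\lesssim\|\mu\|_{W^{15,2}} .
\]
Moreover,
\[
\mu(\ell(x^{-1}y)/T)=\int\check\mu(s)\,e^{\ii s\ell(y)/T}\,e^{\ii s\delta(x,y)/T}\,ds ,
\]
and the middle factor depends on $y$ only. This proves \eqref{e.local}.

Next, $\delta/R=\mu_0(\delta/R)$ for a fixed $\mu_0\in C_c^\infty(\R)$. So Fourier inversion and \eqref{e.group} give $\|\delta\|_{M_4(B\times G)}\lesssim R$. From $e^{\ii s\delta}-1=\ii\int_0^s\delta e^{\ii t\delta}\,dt$ we obtain
\[
\|e^{\ii s\delta}-1\|_{M_4(B\times G)}\lesssim R|s|(1+R|s|)^{13},
\]
and \eqref{e.freeze} follows in the same way.
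\end{proof}

To reassemble dyadic pieces we need the following observation.

\begin{lem}\label{l.orth}
Let $0<r_1<r_2<\cdots$, and let $\psi_k$ be a kernel on $G\times G$ which vanishes unless $r_k<\ell\le r_{k+1}/5$. Let $a$ be a matrix indexed by finite families in $G$, and put $b_k:=\psi_k\circ a$. Then
\[
\Bigl\|\sum_kb_k\Bigr\|_4^2\lesssim\Bigl\|\sum_kb_kb_k^*\Bigr\|_2+\Bigl\|\sum_kb_k^*b_k\Bigr\|_2 .
\]
\end{lem}

\begin{proof}
Each term of $\tr(b_{k_1}^*b_{k_2}b_{k_3}^*b_{k_4})$ involves four pairs $(x,y)$, $(x,y')$, $(x',y')$, $(x',y)$. By \eqref{e.ell}, the value of $\ell$ on any one of them is at most four times its maximum on the other three. So the trace vanishes if the indices are distinct, and Theorem \ref{t.pisier} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.hor}]
By Lemma \ref{l.schur}.a) it suffices to treat $p=4$. Let $\|m\|_{\Hor^{15,2}}\le1$, and let $a$ be a matrix indexed by finite families in $G$, with $\|a\|_4\le1$. Put
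\[
m_k:=\eta(2^{-k}\,\cdot)\,m,\qquad b_k:=m_k(\ell)\circ a .
\]
Since $\ell>\frac12$, we have $m(\ell)\circ a=\sum_{k\ge-1}b_k$, and the sum is finite. We use the constant $c$, the partitions $\cC_R$ and the kernels $\theta_R$ of Lemma \ref{l.cover}, with $\theta_R:=0$ for $R<1$. Fix an integer $\kappa\ge5$ with $2^\kappa\ge16c$.

\emph{Step 1: single pieces.} The kernel $m_k(\ell)$ is supported in $\bigcup\tilde C\times C$, where $C$ runs through $\cC_{2^{k+1}}$. By \eqref{e.local} and Lemma \ref{l.schur}.d) we have $\|m_k(\ell)\|_{M_4}\lesssim1$.

Put $\vartheta_k:=\theta_{2^{k+2}}-\theta_{2^{k-\kappa}}$ and $a_k:=\vartheta_k\circ a$. Then $\vartheta_k=1$ where $2^{k-2}\le\ell\le2^{k+2}$. Also, $\|\vartheta_k\|_{M_\infty}\lesssim1$ and $\sum_{k\ge-1}|\vartheta_k|^2\lesssim1$. Thus the map $a\mapsto(a_k)_k$ is bounded from $S^q$ to $\ell^q(S^q)$ for $q=\infty$ and $q=2$, and hence for $q=4$. As $b_k=m_k(\ell)\circ a_k$, we obtain
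\begin{equation}\label{e.l4}
\sum_k\|b_k\|_4^4\lesssim\sum_k\|a_k\|_4^4\lesssim1 .
\end{equation}

\emph{Step 2: reduction to a square function.} We may restrict all indices to one residue class modulo $\kappa$. Then Lemma \ref{l.orth} applies. Moreover, $\ell(x^{-1}y)=\ell(\tilde y^{-1}\tilde x)$ for $\tilde g:=(g^*)^{-1}$. So transposition preserves the form of the problem, and it suffices to bound $S:=\sum_kb_kb_k^*$. We have
\begin{equation}\label{e.S}
\|S\|_2^2=\sum_k\|b_k\|_4^4+2\sum_{k<l}\|b_k^*b_l\|_2^2 .
\end{equation}

\emph{Step 3: freezing.} Let $k<l$, so that $l\ge k+\kappa$. For $C\in\cC_{2^{k+1}}$ put $b_{k,C}:=b_k\one_C$. Then $b_{k,C}=\one_{\tilde C}\,b_{k,C}$ and $\tilde C\subseteq B(o_C,c2^{k+1})$. Write
\[
\one_{\tilde C}\,b_l=\one_{\tilde C}\,a\,\Delta_{C,l}+\rho_{C,l},
\]
where $\Delta_{C,l}$ is the diagonal matrix with entries $m_l(\ell(o_C^{-1}y))$. On $\tilde C\times G$ one has
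\[
|\ell(x^{-1}y)-\ell(o_C^{-1}y)|\le c2^{k+2}\le2^{l-2}.
\]
Hence the symbol that produces $\rho_{C,l}$ from $\one_{\tilde C}\,a$ is supported where $\vartheta_l=1$. By \eqref{e.freeze},
\[
\|\rho_{C,l}\|_4\lesssim2^{k-l}\|\one_{\tilde C}\,a_l\|_4 .
\]
Using the inequalities of Hölder and Cauchy--Schwarz and Lemma \ref{l.schur}.d), we get
\begin{align*}
\|b_k^*b_l\|_2^2&=\sum_C\|b_{k,C}^*b_l\|_2^2\\
&\lesssim\sum_C\|b_{k,C}^*a\Delta_{C,l}\|_2^2+4^{k-l}\sum_C\|b_k\one_C\|_4^2\,\|\one_{\tilde C}\,a_l\|_4^2\\
&\lesssim\sum_C\|b_{k,C}^*a\Delta_{C,l}\|_2^2+4^{k-l}\|b_k\|_4^2\|a_l\|_4^2 .
\end{align*}
By \eqref{e.l4} the last terms have a bounded sum over $k<l$. Since $\sum_l|m_l|^2\lesssim1$, the sum of the first terms is at most a multiple of
\[
\sum_k\sum_C\|b_{k,C}^*a\|_2^2=\sum_k\|b_k^*a\|_2^2=\tr(Saa^*)\le\|S\|_2 .
\]
Now \eqref{e.S} and \eqref{e.l4} give $\|S\|_2^2\lesssim1+\|S\|_2$. Hence $\|S\|_2\lesssim1$.
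\end{proof}

\section{Applications}\label{s.app}

\subsection*{The Approximation Property}

Fix $\chi\in C_c^\infty(\R)$ with $\chi=1$ on $[0,1]$. By Theorem \ref{t.hor},
\begin{equation}\label{e.chi}
\sup_{r\ge1}\|\chi(\ell/r)\|_{M_4(G)}<\infty ,
\end{equation}
which already shows $\Lambda_4(G)<\infty$. To reach the constant $1$ we compare $\chi(\ell/r)$ with kernels that are almost contractive but not translation invariant.

\begin{lem}\label{l.almost}
For $r\ge1$ and $\varepsilon>0$ there is a kernel $\tau$ on $G\times G$ with $\|\tau\|_{M_\infty}\le1+\varepsilon$ such that $\tau=1$ where $\ell\le r$, and $\tau=0$ where $\ell$ is sufficiently large.
\end{lem}

\begin{proof}
Let $d$ be the pseudometric on $G$ from the proof of Lemma \ref{l.cover}, and let $R$ be large. For a sufficiently small absolute constant $c_1>0$, the functions
\[
f_C(x):=\bigl(1-d(x,C)/(c_1R)\bigr)_+\qquad(C\in\cC_R)
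\]
vanish outside $\tilde C$. The vector $(f_C(x))_C$ has at most $n$ non-zero entries, and one of them equals $1$. Normalizing it, we obtain a map $f$ into the unit sphere of $\ell^2(\cC_R)$ with Lipschitz constant $\lesssim1/R$. The kernel $K(x,y):=\langle f(x),f(y)\rangle$ satisfies $\|K\|_{M_\infty}\le1$ and vanishes for large $\ell$.

Put $\tau:=K+\theta_r(1-K)$. It has the required values. For $C\in\cC_r$ put $h:=f-f(o_C)$. On $\tilde C\times C$ we have $\|h(x)\|,\|h(y)\|\lesssim r/R$ and
\[
1-K(x,y)=\tfrac12\|h(x)\|^2+\tfrac12\|h(y)\|^2-\langle h(x),h(y)\rangle .
\]
Lemma \ref{l.schur} gives $\|\theta_r(1-K)\|_{M_\infty}\lesssim(r/R)^2$, which is small for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.ap}]
Let $r_1\ge1$, $0<\varepsilon\le1$ and $L\in\mathbb N$ be given. Choose kernels $\tau_k$ and radii $r_{k+1}>r_k$ inductively as follows. Let $\tau_k$ be given by Lemma \ref{l.almost} for $r=r_k$, and take $r_{k+1}$ so large that
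\[
\psi_k:=\chi(\ell/r_k)-\tau_k
\]
vanishes where $\ell>r_{k+1}/5$. Note that $\psi_k$ also vanishes where $\ell\le r_k$, and that $\|\psi_k\|_{M_4}\lesssim1$ by \eqref{e.chi}. Lemma \ref{l.orth} therefore yields $\|\sum_{k=1}^L\psi_k\|_{M_4}\lesssim\sqrt L$. Consequently, the function
\[
\varphi:=\frac1L\sum_{k=1}^L\chi(\ell/r_k)\in C_c^\infty(G)
\]
equals $1$ where $\ell\le r_1$ and satisfies $\|\varphi\|_{M_4(G)}\le1+\varepsilon+O(L^{-1/2})$.

Its restriction to a closed subgroup $H$ lies in $C_c^\infty(H)\subseteq A(H)$, and $\|\varphi|_H\|_{M_p(H)}\le\|\varphi\|_{M_4(G)}$ for $\frac43\le p\le4$. Letting $r_1,L\to\infty$ and $\varepsilon\to0$ gives $\Lambda_p(H)\le1$. The reverse inequality holds because the multiplier norm dominates the supremum norm.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.ap}]
One implication is Theorem \ref{t.ap}. For the other, restriction shows that $\Lambda_p(\SL_3(\R))\le\Lambda_p(\SL_3(\C))$. Now apply both parts of Theorem \ref{t.LS}.
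\end{proof}

\subsection*{Multipliers Without Decay}

By the Cauchy estimates, a bounded holomorphic function on a sector around $(0,\infty)$ belongs to $\Hor^{15,2}$. Theorem \ref{t.hor} thus has the following consequence.

\begin{cor}
Let $\frac43\le p\le4$. Then $\sup_{t>0}\bigl\|\,\|g\|^{-t}\bigr\|_{M_p(G)}<\infty$, and
\[
\bigl\|(\log\|g\|)^{\ii s}\bigr\|_{M_p(G)}\lesssim(1+|s|)^{15}\qquad(s\in\R).
\]
\end{cor}

\begin{rems}
1) Our results concern Schur multipliers. They show that the necessary condition $\Lambda_p=1$ from \cite{LS11} is satisfied by $\SL_3(\Z)$ for $\frac43\le p\le4$. They do not show that its noncommutative $L^p$-space has the completely bounded approximation property. For that one would like to pass to Fourier multipliers, and this transference fails in general, already for free groups \cite{GPPW26,Ar26}. Our argument breaks translation invariance through the choice of $e_1$.

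2) For $\SL_n$ with $n\ge4$, the product in \eqref{e.rank} has inner dimension $n-1\ge3$, and the estimates of Section \ref{s.one} are no longer available.
\end{rems}

\appendix
\section{Auxiliary Lemmas}\label{s.aux}

\begin{lem}\label{l.schur}
Let $\sigma,\sigma'\in\C^{I\times J}$.
\begin{itemize}
\item[a)] $\|\sigma\circ\sigma'\|_{M_p}\le\|\sigma\|_{M_p}\|\sigma'\|_{M_p}$, and $\|\sigma\|_{M_{p'}}=\|\sigma\|_{M_p}\le\|\sigma\|_{M_q}$ for $2\le p\le q\le\infty$. If $\sigma(i,j)=\langle u_i,v_j\rangle$ in a Hilbert space, then $\|\sigma\|_{M_\infty}\le\max\|u_i\|\max\|v_j\|$.
\item[b)] If $I$ is split into $n$ parts and $J$ into $n'$ parts, then $\|\sigma\|_{M_\infty}$ is at most $\sqrt{nn'}$ times the largest $M_\infty$-norm of a block.
\item[c)] If $\sigma(i,j)=F_j(t_i)$ with $t_i\in\R^{12}$ and $\|t_i\|\le\rho$, then $\|\sigma\|_{M_\infty}\le c_\rho\max_j\|F_j\|_{C^{13}}$, where $c_\rho$ depends only on $\rho$.
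\item[d)] Let $\cC$ be a partition of $J$, and let $\tilde C\subseteq I$ $(C\in\cC)$ be sets such that each $i$ lies in at most $n$ of them. Then for $2\le p\le\infty$,
\[
\bigl\|(a\one_C)_C\bigr\|_{\ell^p(S^p)}\le\|a\|_p,\qquad\bigl\|(\one_{\tilde C}\,a)_C\bigr\|_{\ell^p(S^p)}\le\sqrt n\,\|a\|_p .
\]
If $\sigma$ is supported in $\bigcup\tilde C\times C$, then $\|\sigma\|_{M_p}\le\sqrt n\,\max_C\|\sigma|_{\tilde C\times C}\|_{M_p}$.
\end{itemize}
\end{lem}

\begin{proof}
a) is standard, see \cite[Section 1]{LS11}.

b) The squared operator norm of a matrix is at most the sum of the squared operator norms of its blocks.

c) Multiply $F_j$ by a fixed cut-off function and expand it in a Fourier series. The coefficients are $O((1+|k|)^{-13})$ uniformly in $j$, which is summable over $\Z^{12}$. Each term is a function of $i$ times a function of $j$.

d) The first two inequalities are clear for $p=2$ and $p=\infty$, and follow by interpolation. For the third, $\sigma\circ a=P^*\operatorname{diag}\bigl(\sigma\circ(\one_{\tilde C}\,a\one_C)\bigr)P'$, where $P\xi:=(\one_{\tilde C}\,\xi)_C$ has norm at most $\sqrt n$ and $P'\xi:=(\one_C\xi)_C$ is isometric.
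\end{proof}

The following is the case $p=4$ of the main inequality of \cite{Pi00}.

\begin{thm}[Pisier, 2000]\label{t.pisier}
Let $(b_k)$ be a finite family of matrices of equal size such that $\tr(b_{k_1}^*b_{k_2}b_{k_3}^*b_{k_4})=0$ whenever $k_1,\dots,k_4$ are distinct. Then
\[
\Bigl\|\sum_kb_k\Bigr\|_4^2\lesssim\Bigl\|\sum_kb_kb_k^*\Bigr\|_2+\Bigl\|\sum_kb_k^*b_k\Bigr\|_2 .
\]
\end{thm}

\begin{lem}\label{l.cover}
There are constants $n,c\ge1$ such that for each $R\ge1$ there is a partition $\cC_R$ of $G$ with the following properties. For $C\in\cC_R$ let
\[
\tilde C:=\{x\in G:\ell(x^{-1}y)\le R\text{ for some }y\in C\}.
\]
\begin{itemize}
\item[a)] Each $x\in G$ lies in at most $n$ of the sets $\tilde C$.
\item[b)] For each $C$ there is $o_C\in G$ with $C\cup\tilde C\subseteq B(o_C,cR)$.
\item[c)] The kernel $\theta_R(x,y):=\sum_C\one_{\tilde C}(x)\one_C(y)$ equals $1$ where $\ell\le R$ and $0$ where $\ell>cR$. Moreover, $\|\theta_R\|_{M_\infty}\le\sqrt n$.
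\end{itemize}
\end{lem}

\begin{proof}
Let $d$ be the pull-back to $G$ of the Riemannian distance on the symmetric space $G/\mathrm{SU}(3)$. The singular value decomposition shows that $\ell(x^{-1}y)\eqsim1+d(x,y)$. By a theorem of Lang and Schlichenmaier \cite{LSc05}, every homogeneous Hadamard manifold has finite Nagata dimension. That is, there are $n$ and $c_0$ such that for every $s>0$ the manifold has a cover by sets of diameter at most $c_0s$, of which every set of diameter at most $s$ meets at most $n$.

Take such a cover with $s$ a large fixed multiple of $R$, make it disjoint and pull it back to $G$. This gives a), b) and the stated values of $\theta_R$. The norm estimate is Lemma \ref{l.schur}.d).
\end{proof}

\end{document}
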